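\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Sc}{{\mathbb S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}

\newtheorem*{theo*}{\sc Theorem}
\newtheorem*{prop*}{\sc Proposition}
\newtheorem*{lemm*}{\sc Lemma}
\newtheorem*{coro*}{\sc Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{\sc Definition}
\theoremstyle{remark}
\newtheorem{rema}{\sc Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Pascal automorphism has a purely singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for the singularity of the spectrum that adapts Fayad's slowly coalescent periodic approximations to systems whose returns occur on small sets and cannot be iterated. We use it to prove that the Pascal automorphism has a purely singular spectrum for each of its Bernoulli measures, which answers a question of M\'ela and Petersen. The result holds for every ordering of the edges of the Pascal graph.
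\end{abstract}

\maketitle

\section{Introduction}

\subsection{} \label{intro}
A basic question about a measure preserving system is whether its spectrum has an absolutely continuous part. For systems built by cutting and stacking, this part is usually excluded by means of returns that affect a fixed proportion of the space. The Pascal automorphism is the simplest adic transformation for which the construction offers no such returns, since each of its towers of stage $n$ has measure $O(n^{-1/2})$. It acts on $X=\{0,1\}^{\NN}$ by
\begin{equation} \label{pascal}
T(0^a1^b\,10\,x')=1^b0^a\,01\,x', \qquad a,b\geq 0,
\end{equation}
and its nonatomic ergodic invariant measures are the Bernoulli measures $\mu_p$, where $p\in(0,1)$ is the probability of the symbol $1$. Our main result is the following.

\begin{theo*}
For every $p\in(0,1)$, the Pascal automorphism $(T,X,\mu_p)$ has a purely singular spectrum.
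\end{theo*}

Whether the spectrum is singular was asked by M\'ela and Petersen \cite[Section 5]{MP}, and the type of the spectrum is raised as an open problem by Vershik in \cite{V3}. We know of no earlier result that rules out an absolutely continuous component, for any value of $p$.

Our starting point is an idea of Fayad \cite{Fa}: returns that take place on sets of vanishing measure can still force singularity, provided that these sets together exhaust the space. We first put this idea in a form that does not require periodicity. We then verify it for the Pascal graph, with an arbitrary ordering of its edges.

\subsection{Localized returns and singular spectra.} \label{crit}
Fayad considers unions $\mathcal C_n$ of small balls, each of which is invariant under $T^{k_n}$ up to an exponentially small relative error. The measure of $\mathcal C_n$ may tend to zero, but almost every point must belong to infinitely many $\mathcal C_n$. On $\mathcal C_n$, the average of a function along a long progression $k_n,2k_n,3k_n,\dots$ shows no cancellation, and this contradicts the existence of a bounded spectral density.

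The Pascal automorphism has half of this structure. Consider the points with $x_1+\dots+x_n=j$ and $x_{n+1}x_{n+2}=10$. They recover their first $n$ coordinates after exactly $\binom nj$ iterations (the Kink Lemma of \cite{MP}). These sets have measure $O(n^{-1/2})$, and almost every point lies in infinitely many of them. But a kink gives a single return, and no long progression of returns. We therefore replace progressions by arbitrary finite sets of times.

Let $(T,X,\mu)$ be an invertible probability preserving system. Let $dz$ be the normalized Lebesgue measure on the unit circle $\Sc$. A {\sl pattern} is a finite nonempty set $Q\subset\ZZ$. We put
$$P_Q(z)=\sum_{q\in Q}z^q,\qquad \kappa(Q)=\frac1{\sqrt{\#Q}}\int_{\Sc}|P_Q(z)|\,dz\in(0,1].$$
A {\sl $Q$-tower} is a disjoint union $\bigcup_{q\in Q}T^qB$, where $B$ is measurable and possibly empty.

\begin{defi*}[Slowly coalescent towers]
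For each $n$, let $(Q_\gamma)_{\gamma\in\Gamma_n}$ be a finite family of patterns. We say that $(T,X,\mu)$ has {\sl slowly coalescent towers} with these patterns if
\begin{enumerate}
\item[(i)] $\displaystyle \sum_n\sum_{\gamma\in\Gamma_n}\sqrt{\kappa(Q_\gamma)}<\infty$;
\item[(ii)] there is a collection of sets $C$, whose indicators span a dense subspace of $L^2(\mu)$, with the following property. For each $C$ and each $n$ there are pairwise disjoint sets $E_\gamma\subset C$, $\gamma\in\Gamma_n$, such that $E_\gamma$ is a $Q_\gamma$-tower and
$$\mu\Big(C\setminus\bigcup_{\gamma\in\Gamma_n}E_\gamma\Big)\mathop{\longrightarrow}_{n\to\infty}0.$$
\end{enumerate}
\end{defi*}

\begin{theo*}[Singularity criterion]
If $(T,X,\mu)$ has slowly coalescent towers, then all its spectral measures are carried by a set of zero Lebesgue measure. This set depends only on the patterns.
\end{theo*}

\begin{rema}
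A progression of length $K$ has $\kappa=O(K^{-1/2}\log K)$, so that (i) holds for the exponentially long progressions of \cite{Fa}. As in that paper, no lower bound is imposed on the measure of an individual tower. The price is that the smallness of $\kappa$ has to outweigh the number of patterns.
\end{rema}

\begin{rema}
The use of the $L^1$ norms of the polynomials $P_Q$ as a test of singularity comes from the work of Bourgain on rank one transformations \cite{Bo}; see also \cite{Kl}. In that setting there is one pattern at each stage.
\end{rema}

\subsection{Spectral type of the Pascal automorphisms.} \label{main}
The Pascal graph has vertices $v=(i,j)$ with integers $i,j\geq0$. From $v$ there is an edge labelled $0$ to $v+(1,0)$ and an edge labelled $1$ to $v+(0,1)$. The {\sl level} of $v$ is $|v|=i+j$. The space $X$ is the set of infinite paths starting at the origin.

An {\sl ordering} declares, at each vertex with $i,j\geq1$, one of the two incoming edges to be {\sl lower} and the other {\sl upper}. Two finite paths of equal length with the same endpoint are compared at the last edge where they differ. The associated adic transformation $T$ replaces the shortest non-maximal initial segment of $x$ by its successor. The paths whose first $n$ edges form a maximal path have $\mu_p$-measure at most $(n+1)\max(p,1-p)^n$, and the same is true for minimal paths. Hence $T$ is defined and invertible almost everywhere. It preserves $\mu_p$, because two finite paths from the origin with the same endpoint have the same weight. We obtain (\ref{pascal}) when every lower edge has the label $0$. General orderings were studied by Frick, Petersen and Shields \cite{FPS}.

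The map (\ref{pascal}) first appeared in the work of Hajian, Ito and Kakutani \cite{HIK}, who proved its ergodicity. Vershik \cite{V1} introduced it independently as an example of an adic transformation. Janvresse and de la Rue \cite{JR} showed that it is loosely Bernoulli. M\'ela and Petersen \cite{MP} computed the limit laws of return times and the complexity of a symbolic model, and proved that this model is topologically weakly mixing.

Work on the spectrum has concentrated on eigenvalues. Their relation with the multiples of binomial coefficients modulo one is studied in \cite{AP}. Vershik conjectured that there are no nontrivial eigenvalues and outlined an approach in \cite{V2}; see the comments in \cite{V4,KL}. Our arguments concern the other end of the Lebesgue decomposition. They neither use nor address that conjecture, and they say nothing about the spectral multiplicity.

Theorem \ref{intro} is contained in the following statement.

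\begin{theo*}
For every ordering of the Pascal graph there is a Borel set $\cZ\subset\Sc$ of zero Lebesgue measure such that, for every $p\in(0,1)$, all the spectral measures of $(T,X,\mu_p)$ are carried by $\cZ$.
\end{theo*}

Spectral measures of bounded functions integrate along a mixture of invariant measures. Also, two systems whose spectral types on the functions of zero mean are mutually singular are disjoint \cite{HP}. We thus obtain

\begin{coro*}
For every ordering and every probability $\nu$ on $(0,1)$, the system $(T,X,\int\mu_p\,d\nu(p))$ has a purely singular spectrum. Each $(T,X,\mu_p)$ is disjoint from all systems with Lebesgue spectrum, and no nonzero function in $L^2(\mu_p)$ has square summable correlations.
\end{coro*}

The main step is to bound $\kappa$ for the pattern formed by all the paths between two vertices. The corresponding polynomial is a sum over lattice paths of products of phases, and so resembles the partition function of a directed polymer in dimension $1+1$. From that subject we borrow the scheme of a change of measure followed by coarse graining, as in Comets and Vargas \cite{CV} and Lacoin \cite{La}. The weights there are positive and independent, whereas ours are unimodular and tied by Pascal's rule, and we use no result from these papers. Our change of measure is a product of Riesz type (compare \cite{Pe}), built from the return times of the kinks.

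Section \ref{S2} contains the proof of the criterion, and Section \ref{S3} that of Theorem \ref{main}. Statements are referred to by the number of their subsection.

\section{Slowly coalescent towers} \label{S2}

We write $Uf=f\circ T^{-1}$, and $\sigma_f$ for the spectral measure of $f$ with respect to $U$.

\subsection{} \label{onetower}
To a pattern $Q$ we attach the set
$$A(Q)=\{z\in\Sc:\ |P_Q(z)|^2>\kappa(Q)\,\#Q\}.$$

\begin{lemm*}
The Lebesgue measure of $A(Q)$ is at most $\sqrt{\kappa(Q)}$. Every $Q$-tower $E$ satisfies $\sigma_{\one_E}(\Sc\setminus A(Q))\leq\kappa(Q)$.
\end{lemm*}

\begin{proof}
The first assertion is Markov's inequality for $|P_Q|$. If $B$ is the base of $E$, then $\one_E=P_Q(U)\one_B$, so that $\sigma_{\one_E}=|P_Q|^2\sigma_{\one_B}$. The mass of this measure outside $A(Q)$ is at most $\kappa(Q)\,\#Q\,\mu(B)=\kappa(Q)\mu(E)$.
\end{proof}

\subsection{Proof of Theorem \ref{crit}.}
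Put
$$A_n=\bigcup_{\gamma\in\Gamma_n}A(Q_\gamma),\qquad \cZ=\bigcap_m\bigcup_{n\geq m}A_n.$$
By (i), Lemma \ref{onetower} and the Borel--Cantelli Lemma, $\cZ$ has zero Lebesgue measure. Let $\Pi_n$ be the spectral projection of $U$ corresponding to $\Sc\setminus A_n$. For $C$ as in (ii), Lemma \ref{onetower} gives
$$\|\Pi_n\one_C\|_2\leq\sum_{\gamma\in\Gamma_n}\sqrt{\kappa(Q_\gamma)}+\mu\Big(C\setminus\bigcup_{\gamma\in\Gamma_n}E_\gamma\Big)^{1/2}\longrightarrow0.$$
Hence $\bigcap_{n\geq m}(\Sc\setminus A_n)$ is $\sigma_{\one_C}$-null for every $m$, which means that $\sigma_{\one_C}$ is carried by $\cZ$. The functions whose spectral measure is carried by $\cZ$ form a closed subspace, and the theorem follows. \qed

\subsection{} \label{sums}
To check (i) we will add up patterns that live on well separated scales.

\begin{lemm*}
Let $0<\eta\leq1$. For $1\leq b\leq J$, let $g_b$ be a positive integer and $Q_b\subset[0,\ell_b]\cap g_b\ZZ$ a pattern with $\#Q_b\leq K$ and $\kappa(Q_b)\leq\eta$. Assume that
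$$g_b\geq10\sqrt K\,\eta^{-1}(\ell_1+\dots+\ell_{b-1})\qquad\text{for }2\leq b\leq J.$$
Then $\kappa(Q_1+\dots+Q_J)\leq(4\eta)^J$.
\end{lemm*}

\begin{proof}
Since $g_b>\ell_1+\dots+\ell_{b-1}$, each element of the sum has a unique representation. The polynomial of the sum is therefore $\prod_bP_{Q_b}$. Let
$$f_b(\theta)=\eta+|P_{Q_b}(e^{2\pi i\theta})|/\sqrt{\#Q_b}.$$
This function has period $1/g_b$ and mean at most $2\eta$. Its logarithm is Lipschitz with constant $2\pi\ell_b\sqrt K/\eta$. Thus, on an interval $I$ of length $1/g_b$, the logarithm of $F=f_1\cdots f_{b-1}$ oscillates by at most $2\pi/10<\log2$. It follows that
$$\int_IFf_b\leq2\eta\,|I|\sup_IF\leq4\eta\int_IF.$$
We sum over a partition of $[0,1]$ into such intervals. By induction, $\int_0^1f_1\cdots f_J\leq(4\eta)^J$.
\end{proof}

\section{Application: the Pascal automorphisms} \label{S3}

We now prove Theorem \ref{main}. The ordering is fixed throughout, and no constant depends on it.

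\subsection{Reduction to patterns.} \label{patterns}
The number of paths from the origin to $v=(i,j)$ is the {\sl height} $h(v)=\binom{i+j}{j}$. If $i,j\geq1$, let $v^-$ be the source of the lower edge into $v$. The {\sl rank} of a finite path $w$, starting at any vertex, is
$$r(w)=\sum h(v^-),$$
where the sum is over the vertices $v$ that $w$ enters by an upper edge.

If $w$ starts at the origin, then $r(w)$ is the number of smaller paths with the same endpoint. The rank is also additive under concatenation. Consequently, if $x'$ is obtained from $x\in X$ by replacing a segment $w$ by a segment $w'$ with the same two ends, then
\begin{equation} \label{move}
x'=T^{\,r(w')-r(w)}x.
\end{equation}
For two vertices $u,t$ joined by a path, $r$ is injective on the paths from $u$ to $t$. Its values form a pattern
$$Q(u,t)\subset[0,h(t)].$$

\subsection{Choice of the vertices.} \label{free}
Let $D$ be a large integer and let
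$$L=5D^5.$$
Let $t=(i,j)$ with $i,j\geq L$. The vertices that lie $L$ levels below $t$ and are joined to it have heights
$$h_\ell=h\big(t-(L-\ell,\ell)\big),\qquad0\leq\ell\leq L.$$
We call $t$ {\sl free} if $\sum_\ell n_\ell h_\ell\neq0$ for every nonzero integer vector $(n_\ell)$ with $\max|n_\ell|\leq4^L$.

\begin{lemm*}
For large $D$, each level contains at most $2^{3L^2}$ vertices $t$ with $i,j\geq L$ that are not free. Moreover, for every $t$ with $i,j\geq L$, the integer $g(t)=\gcd(h_0,\dots,h_L)$ satisfies
$$g(t)\geq h(t)\,|t|^{-L},$$
and $Q(u,t)\subset g(t)\ZZ$ whenever $|u|=|t|-L$.
\end{lemm*}

\begin{proof}
Put $n=|t|$ and $(x)_\ell=x(x-1)\cdots(x-\ell+1)$. Then
$$h_\ell=\varrho\,\omega_\ell(j),\qquad \varrho=\frac{(n-L)!}{i!\,j!},\qquad \omega_\ell(x)=(x)_\ell\,(n-x)_{L-\ell}.$$
The polynomials $\omega_0,\dots,\omega_L$ have degree $L$. They are linearly independent, because for $x\in\{0,\dots,L\}$ we have $\omega_\ell(x)=0$ if $\ell>x$, while $\omega_x(x)\neq0$. So each nonzero vector $(n_\ell)$ gives a relation for at most $L$ values of $j$. The first assertion follows, since $L(2\cdot4^L+1)^{L+1}\leq2^{3L^2}$ for large $L$.

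The $\omega_\ell(j)$ are positive integers, so $g(t)\geq\varrho=h(t)/(n)_L\geq h(t)n^{-L}$. Finally, by Pascal's rule, every height occurring in the rank of a path from $u$ to $t$ is an integer combination of $h_0,\dots,h_L$.
\end{proof}

\subsection{The estimate for one block.} \label{block}
The following proposition is the heart of the proof.

\begin{prop*}
Let $0<\delta<1/2$. There are $c>0$ and $D_0$, depending only on $\delta$, with the following property. If $D\geq D_0$, if $t$ is free, and if $u=t-(L-l,l)$ with $\delta L\leq l\leq(1-\delta)L$, then
$$\kappa\big(Q(u,t)\big)\leq e^{-cD}.$$
\end{prop*}

We postpone its proof to the end of the section and deduce the theorem from it first.

\subsection{Proof of Theorem \ref{main}.}
Fix $0<\delta<1/2$. It is enough to find one null set that works for all $p\in(\delta,1-\delta)$, since we can then take the union along a sequence $\delta\to0$. For large $D$, put
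$$J=L^3,\qquad N=2^J,\qquad M=L^5.$$
The {\sl itinerary} of $x\in X$ is the sequence $\gamma=(u_1,t_1,\dots,u_J,t_J)$ of its vertices at the levels
$$|u_b|=N+(b-1)M,\qquad |t_b|=|u_b|+L.$$
All these levels are less than $2N$. Let $\Gamma_D$ be the set of itineraries such that, for every $b$,
\begin{itemize}
\item both coordinates of $t_b$ are at least $\delta N$, and $t_b$ is free;
\item both coordinates of $t_b-u_b$ are at least $\delta L$.
\end{itemize}
For $\gamma\in\Gamma_D$ we put
$$Q_\gamma=Q(u_1,t_1)+\dots+Q(u_J,t_J).$$
These patterns do not depend on $p$. We check the two conditions of Definition \ref{crit}.

\smallskip
\noindent{\sl Condition} (i). An edge leaving $(i,j)$ multiplies the height by $1+j/(i+1)$ or by $1+i/(j+1)$. Between $t_1$ and $t_J$, both factors are at least $1+\delta/2$. With Lemma \ref{free} this gives
$$g(t_b)\geq(2N)^{-L}h(t_b)\geq2^{-L^4-L}\,(1+\delta/2)^{L^5}\,h(t_{b-1}).$$
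For large $D$, the right side exceeds $10\cdot2^{L/2}e^{cD}J\,h(t_{b-1})$. By Proposition \ref{block}, Lemma \ref{sums} applies with $\eta=e^{-cD}$, $K=2^L$ and $\ell_b=h(t_b)$. It yields $\kappa(Q_\gamma)\leq(4e^{-cD})^J$.

The number of itineraries is at most $(N+1)(M+1)^{2J}\leq\big(3(M+1)^2\big)^J$. Since $M$ is a polynomial in $D$, we get for large $D$
$$\sum_{\gamma\in\Gamma_D}\sqrt{\kappa(Q_\gamma)}\leq\big(6(M+1)^2e^{-cD/2}\big)^J\leq2^{-J}.$$
This bound is summable in $D$.

\smallskip
\noindent{\sl Condition} (ii). Let $p\in(\delta,1-\delta)$. Let $C$ be a cylinder defined by an initial word, and let $D$ be so large that this word is shorter than $N$. Let $E_\gamma$ be the set of points of $C$ with itinerary $\gamma$. In a point of $E_\gamma$, the $J$ segments from $u_b$ to $t_b$ can be changed arbitrarily and independently without leaving $E_\gamma$. Let $E_\gamma^0$ be the subset on which all these segments are minimal. By (\ref{move}), $E_\gamma$ is a $Q_\gamma$-tower with base $T^{-\min Q_\gamma}E^0_\gamma$.

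A given vertex of level at least $N$ is visited with $\mu_p$-probability $O_p(N^{-1/2})$. By Lemma \ref{free} and Hoeffding's inequality, there is $c_p>0$ such that the set of points whose itinerary is not in $\Gamma_D$ has measure
$$O_p\Big(L^3\big(2^{3L^2-L^3/2}+e^{-c_pL}\big)\Big).$$
This tends to zero. Theorem \ref{crit} now gives the result. \qed

\medskip
The rest of the paper is the proof of Proposition \ref{block}. We fix $\delta$, $t$, $u$ and $l$ as in its statement, and we take $D$ large in terms of $\delta$. In particular $24L<2^{3D}$.

\subsection{Formal heights.} \label{formal}
For $0\leq k\leq L$, {\sl row} $k$ consists of the vertices $v=t-(\alpha,\beta)$ with $\alpha,\beta\geq0$ and $\alpha+\beta=L-k$. Thus $u$ is in row $0$ and $t$ is in row $L$. To such a vertex $v$ we attach an abscissa and a polynomial,
$$\xi(v)=\beta+k/2\in[0,L],\qquad H_v(y)=y^\beta(1+y)^k.$$
In a given row the abscissas are spaced by $1$. If $k\geq1$, then $v$ has two incoming edges. Their sources have abscissas $\xi(v)\pm\frac12$, and their polynomials add up to $H_v$. Writing $\dot R=R'(1)$ for a polynomial $R$, we have
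\begin{equation} \label{jet}
H_v(1)=2^k,\qquad\dot H_v=2^k\xi(v)\in2^{k-1}\ZZ.
\end{equation}
Let $\Lambda$ be the linear form on polynomials of degree at most $L$ defined by $\Lambda(y^\ell)=h_\ell$. Pascal's rule gives $\Lambda H_v=h(v)$. Since $t$ is free,
\begin{equation} \label{F}
\Lambda R=0\ \Longrightarrow\ R=0\qquad\text{if $R$ has integer coefficients bounded by $4^L$.}
\end{equation}

\smallskip
\noindent{\sl Paths.} We identify a path from row $0$ to $t$ with the integer $a=\sum_{k<L}a_k2^k$, where $a_k=1$ if its edge from row $k$ to row $k+1$ is upper, and $a_k=0$ otherwise. This is a bijection onto $\{0,\dots,2^L-1\}$, since the path is recovered by descending from $t$ and reading the digits from the top. Let $v_k(a)$ be the vertex of $a$ in row $k$. It depends only on the digits $a_k,\dots,a_{L-1}$. Put
$$\cA=\{a:\ v_0(a)=u\},\qquad P=P_{Q(u,t)}=\sum_{a\in\cA}z^{r(a)}.$$

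As $a'$ runs through the $2^k$ integers with prescribed digits $a'_k,\dots,a'_{L-1}$, the polynomials $H_{v_0(a')}$ add up to $H_{v_k(a')}$. The {\sl formal rank} of $a$ therefore has the two expressions
\begin{equation} \label{R}
R_a=\sum_{k<L}a_kH_{v_{k+1}(a)^-}=\sum_{a'<a}H_{v_0(a')}.
\end{equation}
The first one is a sum over the edges of $a$, and shows that $\Lambda R_a=r(a)$. The second one gives
\begin{equation} \label{Rjet}
R_a(1)=a,\qquad\dot R_a=\sum_{a'<a}\xi(v_0(a')),\qquad|\dot R_a-\dot R_{a'}|\leq L|a-a'|.
\end{equation}

\smallskip
\noindent{\sl Kinks.} Let $v$ be in row $k+2$. Four paths lead from row $k$ to $v$, and two of them start at $v-(1,1)$. Let $m_v$ be the increase of the formal rank when the smaller of these two segments is replaced by the larger. It is the sum of the $H_{v'}$ over the initial vertices $v'$ of those of the four paths that lie between the two, the smaller being included and the larger excluded. Let $d_v\in\{1,2,3\}$ be the number of terms. Then
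\begin{equation} \label{m}
m_v(1)=d_v2^k,\qquad\dot m_v\in2^{k-1}\ZZ\cap[0,3L2^k].
\end{equation}
Also, $m_v$ is the product of $(1+y)^k$, a power of $y$, and a polynomial of degree at most $2$.

All the vertices $v'$ satisfy $|\xi(v')-\xi(v)|\leq1$, and the first one satisfies $\xi(v')=\xi(v)$. Hence $|\dot m_v/m_v(1)-\xi(v)|<1$. It follows that
\begin{equation} \label{two}
\text{at most two vertices $v$ of a row have a given pair $(m_v(1),\dot m_v)$.}
\end{equation}

\subsection{Choice of the test function.} \label{test}
We use the $D^4$ row numbers
$$\cK=\{4D,\,8D,\,\dots,\,4D^5\}.$$
Since $12L<2^{4D}$, we see by considering the lowest nonzero term that, for integers $n_k$,
\begin{equation} \label{sep}
\sum_{k\in\cK}n_k2^{k-1}=0\ \text{ and }\ \max|n_k|\leq12L\quad\Longrightarrow\quad n_k=0\text{ for all }k.
\end{equation}
For $k\in\cK$, let $V_k$ be the set of vertices $t-(\alpha,\beta)$ of row $k+2$ such that
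$$|\beta-(L-k-2)\,l/L|\leq D^3.$$
Then $\#V_k\leq3D^3$. For a constant $0<\eps\leq1/6$ to be chosen later, let
$$\lambda=\eps D^{-3},\qquad\Phi_k(z)=\frac12\sum_{v\in V_k}\ \sum_{s=\pm1}z^{\,s\Lambda m_v},\qquad\Psi=\prod_{k\in\cK}(1-\lambda\Phi_k).$$
The $\Phi_k$ are real and $|\lambda\Phi_k|\leq1/2$. So $\Psi>0$, and the Cauchy--Schwarz inequality gives
\begin{equation} \label{CS}
\Big(\int|P|\,dz\Big)^2\leq\int\Psi^{-1}dz\ \int\Psi|P|^2dz.
\end{equation}

Here is the reason for this choice. A given kink is used by very few paths, but a typical path has a kink in a fixed proportion of the $D^4$ sets $V_k$. So $\sum_k\Phi_k$ should be of order $D^4$ for the measure $|P|^2dz$, while its standard deviation for $dz$ is only of order $D^{7/2}$. This is the form that slow coalescence takes inside one block.

\begin{lemm*}
$\displaystyle\int\Psi^{-1}dz\leq e^{6\eps^2D}$.
\end{lemm*}

\begin{proof}
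For $|x|\leq1/2$ we have $(1-x)^{-1}\leq1+x+2x^2$. We expand $\prod_k(1+\lambda\Phi_k+2\lambda^2\Phi_k^2)$ into monomials. They have positive coefficients, and their exponents are of the form $\Lambda(\sum_kY_k)$, where each $Y_k$ is $0$, or $\pm m_v$, or $\pm m_v\pm m_{v'}$ with $v,v'\in V_k$.

If the exponent vanishes, then $\sum_kY_k=0$ by (\ref{F}). By (\ref{m}) and (\ref{sep}), this forces $Y_k(1)=\dot Y_k=0$ for every $k$. No term of $\Phi_k$ satisfies this condition. By (\ref{two}), at most $4\,\#V_k$ terms of $\Phi_k^2$ satisfy it, each with coefficient $1/4$. The integral is thus at most
$$\prod_{k\in\cK}(1+2\lambda^2\#V_k)\leq e^{6\eps^2D}.\qedhere$$
\end{proof}

\subsection{Regular paths.} \label{regular}
To estimate the last integral in (\ref{CS}), we need to know that a typical path admits only local modifications of the relevant kind. For $a\in\cA$, $k\in\cK$, $v\in V_k$ and $s=\pm1$, put
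$$a^{v,s}=a+s\,d_v2^k.$$
Suppose that the digits $a_{k+2},\dots,a_{k+D-1}$ are not all equal. Then the carry is absorbed, so $a^{v,s}$ is a path whose digits differ from those of $a$ only in the positions $k,\dots,k+D-1$. In this case we put
$$Y^{v,s}=R_{a^{v,s}}-R_a-s\,m_v.$$
We say that $a\in\cA$ is {\sl regular} if the following hold.

\begin{enumerate}
\item[(R1)] For every $k\in\cK$, the digits $a_{k+2},\dots,a_{k+D-1}$ are not all equal.
\item[(R2)] For every $k\in\cK$, $v\in V_k$ and $s=\pm1$,
$$|\dot Y^{v,s}|<2^{k-D-1}\quad\Longrightarrow\quad v_{k-D}(a^{v,s})=v_{k-D}(a).$$
\item[(R3)] For at least $\delta D^4/2$ values of $k\in\cK$, we have $v_{k+2}(a)\in V_k$ and $v_k(a)=v_{k+2}(a)-(1,1)$.
\end{enumerate}

\begin{lemm*}
There is $c_1=c_1(\delta)>0$ such that, for large $D$, at most $e^{-c_1D}\#\cA$ paths of $\cA$ are not regular.
\end{lemm*}

\begin{proof}
Descend from $t$ by $L$ independent steps, each along the edge labelled $1$ with probability $l/L$. This walk ends at $u$ with probability at least $1/(L+1)$, because $l$ is the mode of the binomial law. Conditioned on ending at $u$, it is uniform on $\cA$. It is therefore enough to show that, for the unconditioned walk, each of (R1)--(R3) fails with probability exponentially small in $D$. Note that, given the higher digits, each digit takes either value with probability at most $1-\delta$.

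Condition (R1) fails with probability at most $2D^4(1-\delta)^{D-2}$.

For (R3), Hoeffding's inequality shows that $v_{k+2}(a)\notin V_k$ with probability at most $2e^{-2D^6/L}=2e^{-2D/5}$. The events $v_k(a)=v_{k+2}(a)-(1,1)$, $k\in\cK$, are independent and have probability at least $2\delta(1-\delta)\geq\delta$. So fewer than $\delta D^4/2$ of them occur with probability at most $e^{-\delta^2D^4/2}$.

For (R2), fix $k$, $v$ and $s$. Condition on the digits $a_k,\dots,a_{L-1}$, and assume that they satisfy (R1) at $k$. Write
$$a=A+n,\qquad a^{v,s}=A^*+n,$$
where $A$ and $A^*$ are now fixed multiples of $2^k$, and $0\leq n<2^k$. Below row $k$, the paths $A+n$ and $A^*+n$ are driven by the same digits. At each step down, the difference of their abscissas is an integer that changes by at most $1$. Once it is zero it remains zero, since the two paths then coincide. So the two paths never cross.

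Suppose that $\xi(v_k(A^*))\geq\xi(v_k(A))$; in the other case all the signs below are reversed. By (\ref{Rjet}) and the absence of crossing, the function
$$\varphi(n)=\dot R_{A^*+n}-\dot R_{A+n}$$
is nondecreasing. Cut $[0,2^k)$ into $2^D$ intervals of length $2^{k-D}$. On each interval, the vertices $v_{k-D}(A+n)$ and $v_{k-D}(A^*+n)$ are constant. Call the interval {\sl split} if these two vertices differ. By (\ref{jet}), the increase of $\varphi$ across a split interval is $2^{k-D}$ times the difference of their abscissas. It is therefore at least $2^{k-D}$.

If (R2) fails for $(k,v,s)$, then $n$ lies in a split interval and $|\varphi(n)-s\,\dot m_v|<2^{k-D-1}$. Such values of $n$ cannot occur in three different intervals, because $\varphi$ would increase by at least $2^{k-D}$ across the middle one. Hence the digits $a_{k-D},\dots,a_{k-1}$ are restricted to at most two words, and this has probability at most $2(1-\delta)^D$. There are at most $6D^7$ triples $(k,v,s)$, so the lemma follows.
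\end{proof}

\subsection{Counting the returns.} \label{count}
Given $a\in\cA$, a {\sl return} of $a$ consists of a set $S\subset\cK$ and of pairs $(v^k,s_k)\in V_k\times\{\pm1\}$, $k\in S$, such that
\begin{equation} \label{return}
R_{a'}-R_a=\sum_{k\in S}s_k\,m_{v^k}\qquad\text{for some }a'\in\cA.
\end{equation}
Evaluating at $y=1$, we see that $a'$ is unique:
\begin{equation} \label{aprime}
a'=a+\sum_{k\in S}s_k\,d_{v^k}2^k.
\end{equation}
The polynomials $R_a$ and $m_v$ have nonnegative coefficients, which are thus bounded by their values at $1$. So (\ref{F}) applies to the difference of the two sides of (\ref{return}). Expanding $\Psi|P|^2$, we obtain
\begin{equation} \label{W}
\int\Psi|P|^2dz=\sum_{a\in\cA}W(a),\qquad W(a)=\sum_{\text{returns of }a}(-\lambda/2)^{\#S}.
\end{equation}

\begin{lemm*}
For every $a\in\cA$ we have $|W(a)|\leq e^{6\eps D}$. If $a$ is regular, then $0\leq W(a)\leq e^{-\eps\delta D/4}$.
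\end{lemm*}

\begin{proof}
Given $S$, there are $6^{\#S}$ choices for the numbers $s_k$ and $d_{v^k}$. They determine $a'$ by (\ref{aprime}), and hence they determine $\sum_ks_k\dot m_{v^k}$. By (\ref{m}) and (\ref{sep}), they determine each $\dot m_{v^k}$. By (\ref{two}), at most $2^{\#S}$ choices remain for the vertices. Thus
$$|W(a)|\leq(1+6\lambda)^{D^4}\leq e^{6\eps D}.$$

Now let $a$ be regular. Call $(v,s)\in V_k\times\{\pm1\}$ a {\sl local move} at $k$ if
$$v_{k-D}(a^{v,s})=v_{k-D}(a)\qquad\text{and}\qquad Y^{v,s}=0.$$
The first condition means that the paths $a$ and $a^{v,s}$ differ only between rows $k-D$ and $k+D$. These ranges of rows are disjoint for different $k\in\cK$. As $R_a$ is a sum over edges, any choice of one local move at each element of a set $S$ is a return. We claim that every return is of this form.

Consider a return, and list $S$ as $k_1>k_2>\dots>k_e$. Write $a^*_i$, $Y_i$, $m_i$ and $d_i$ for $a^{v,s}$, $Y^{v,s}$, $m_v$ and $d_v$ when $(v,s)=(v^{k_i},s_{k_i})$. Put
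$$a^{(i)}=a+\sum_{j\leq i}s_{k_j}d_j2^{k_j},$$
so that $a^{(e)}=a'$. We first show by induction on $i$ that
\begin{equation} \label{ind}
v_{k_i-D}(a^*_i)=v_{k_i-D}(a)\qquad\text{and}\qquad\dot Y_i=0.
\end{equation}

Assume (\ref{ind}) for the indices $j<i$. We read the digits of $a^{(i)}$ from the top, using (R1). Down to row $k_i+D$, this path follows $a$, except that it follows $a^*_j$ between rows $k_j+D$ and $k_j-D$ for each $j<i$. Below row $k_i+D$ it follows $a^*_i$. By the first expression in (\ref{R}),
\begin{equation} \label{add}
R_{a^{(i)}}-R_a=\sum_{j\leq i}(R_{a^*_j}-R_a).
\end{equation}
Equation (\ref{return}) then becomes
\begin{equation} \label{Ysum}
Y_1+\dots+Y_i=R_{a^{(i)}}-R_{a'}+\sum_{j>i}s_{k_j}m_j.
\end{equation}
We differentiate at $y=1$. Since $|a^{(i)}-a'|\leq6\cdot2^{k_i-4D}$, we get from (\ref{Rjet}), (\ref{m}) and the induction hypothesis
$$|\dot Y_i|\leq12L\,2^{k_i-4D}<2^{k_i-D-1}.$$
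By (R2), the first half of (\ref{ind}) holds. Then $Y_i$ is an integer combination of polynomials $H_{v'}$ with $v'$ in rows $k_i-D$ and above. So $\dot Y_i\in2^{k_i-D-1}\ZZ$ by (\ref{jet}), and hence $\dot Y_i=0$. This proves (\ref{ind}).

It remains to show that each $Y_i$ vanishes. Taking $i=e$ in (\ref{Ysum}) gives $Y_1+\dots+Y_e=0$. We compare the orders of vanishing at $y=-1$. Write $k=k_i$. The difference $R_{a^*_i}-R_a$ involves only vertices in rows $k-D,\dots,k+D-1$ from which there is a path to $v_{k+D}(a)$. It is therefore the product of $(1+y)^{k-D}$, a power of $y$, and a polynomial of degree at most $2D$. Also, $m_i/(1+y)^{k-D}$ has at most $D+3$ nonzero coefficients. Hence $Y_i/(1+y)^{k-D}$ is a polynomial with at most $3D+4$ nonzero coefficients.

A nonzero polynomial with at most $q$ nonzero coefficients vanishes at $-1$ to order at most $q-1$. (This is Haj\'os's lemma: divide by the largest possible power of $y$, differentiate, and use induction on $q$.) So if $Y_i\neq0$, its order at $-1$ lies in
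$$[k_i-D,\ k_i+2D+3].$$
These intervals are pairwise disjoint, since the $k_i$ are at least $4D$ apart. Nonzero polynomials with distinct orders at a point cannot add up to zero. Thus every $Y_i$ vanishes, which proves the claim.

Let $N_k$ be the number of local moves at $k$. The claim gives
$$W(a)=\prod_{k\in\cK}\Big(1-\frac\lambda2N_k\Big).$$
In a local move, $s$ and $d_v$ determine $m_v$. So $N_k\leq12$ by (\ref{two}), and every factor lies in $[0,1]$. If $k$ is one of the values counted in (R3), then exchanging the labels of the two edges of $a$ between rows $k$ and $k+2$ is a local move, with $v=v_{k+2}(a)$. So $N_k\geq1$ for at least $\delta D^4/2$ values of $k$, and
$$W(a)\leq e^{-\lambda\delta D^4/4}=e^{-\eps\delta D/4}.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{block}.}
The constant $c_1$ of Lemma \ref{regular} does not depend on $\eps$, so we may take $\eps=\min(\delta/48,\,c_1/7)$. We have $\#Q(u,t)=\#\cA$. Combining (\ref{CS}) and (\ref{W}) with Lemmas \ref{test}, \ref{regular} and \ref{count}, we get
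$$\kappa\big(Q(u,t)\big)^2\leq e^{6\eps^2D}\Big(e^{-\eps\delta D/4}+e^{(6\eps-c_1)D}\Big)\leq2e^{-\eps\delta D/8}.$$
For large $D$ this is the required bound, with $c=\eps\delta/20$. \qed

\end{document}
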